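\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6in, 9in}]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{remark*}{Remark}
\newtheorem{corollary}{Corollary}
\newcommand{\veps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}

\title{Low moments of character sums over primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the mean of $|\sum_{p\le x}\chi(p)\log p|$ over the non-principal characters modulo a large prime $q$ has order $\sqrt{x\log x}$ for all $2\le x\le q\log q$. The usual fourth moment argument stops near $x=q^{1/2}$. For $x\le q^{1-\veps}$ we obtain the same conclusion for every dense set of primes. We also prove the expected lower bound for the moment of order $\frac43$ when $x\le q^{3/2-\veps}$. It follows that the variance of the primes in progressions to any prime modulus $x^{2/3+\veps}\le q\le x$ is $\gg x\log x$, a bound which Friedlander and Goldston obtained under the Generalized Riemann Hypothesis. All our results are unconditional.
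\end{abstract}

\section{Introduction}
For a Dirichlet character $\chi$ put
$$\theta(x,\chi)=\sum_{p\le x}\chi(p)\log p .$$
Throughout, $q$ is a large prime. For a function $F$ on the characters modulo $q$ and $s>0$ we write
$$\|F\|_s=\Big(\frac1{q-1}\sum_{\chi\ne\chi_0}|F(\chi)|^s\Big)^{1/s}.$$
Orthogonality gives the second moment of any character sum of length less than $q$. This does not determine how large the sum usually is, because the second moment may come from a few characters. For sums over all integers that is what happens.

\begin{theorem*}[Harper \cite{Har1}]
For $1\le x\le q$ we have
$$\Big\|\sum_{n\le x}\chi(n)\Big\|_1\ll\frac{\sqrt x}{\big(\log\log(10\min(x,q/x))\big)^{1/4}}.$$
\end{theorem*}

A matching lower bound for $x\le q^{0.499}$ is proved in \cite{Har2}. Our main result determines the order of the low moments of the sum over primes. Here there is no cancellation beyond the square root, at any length up to the modulus.

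\begin{theorem}[Low moments]\label{main}
Let $0<s\le2$. For all sufficiently large primes $q$ and all $2\le x\le q\log q$ we have
$$\|\theta(x,\chi)\|_s\asymp_s\sqrt{x\log x}.$$
Moreover, $|\theta(x,\chi)|\ge c\sqrt{x\log x}$ for at least $cq$ characters $\chi$ modulo $q$, where $c>0$ is an absolute constant.
\end{theorem}

For $x\le q^{1/2}$ this is easy. The congruence $p_1p_2\equiv p_3p_4\pmod q$ then has only trivial solutions, so the fourth moment is controlled by the second. For larger $x$ the same argument would need the number of solutions with an error $O(\pi(x)^2)$, and a sieve bound in its place loses a factor $x/(q^{1/2}\log x)$. Under the Generalized Riemann Hypothesis (GRH) one can use the pointwise bound $\theta(x,\chi)\ll x^{1/2}(\log qx)^2$ instead, but this still loses a power of $\log x$. We know of no earlier bound of the right order for $x\ge q^{1/2+\veps}$.

The result persists for dense sets of primes, with no assumption on their distribution.

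\begin{theorem}[Dense sets of primes]\label{dense}
Let $\alpha,\veps>0$ and $0<s\le 2$. Let $q$ be a sufficiently large prime, let $2\le x\le q^{1-\veps}$, and let $\mathcal A$ be any set of at least $\alpha\pi(x)$ primes not exceeding $x$. Then
$$\Big\|\sum_{p\in\mathcal A}\chi(p)\Big\|_s\asymp_{\alpha,\veps,s}|\mathcal A|^{1/2}.$$
\end{theorem}

Theorem \ref{main} is deduced from a lower bound which holds in a longer range.

\begin{proposition}\label{key}
Let $\veps>0$. For all sufficiently large primes $q$ and all $2\le x\le q^{3/2-\veps}$ we have
$$\|\theta(x,\chi)\|_{4/3}\gg_\veps\sqrt{x\log x}.$$
\end{proposition}

To prove it we correlate $\theta(x,\chi)$ with a function whose fourth moment can be estimated, and apply H\"older's inequality, as Rudnick and Soundararajan \cite{RS} do for $L$-functions. Our function is a Gauss sum times a polynomial $P(\chi)$, and is the Poisson dual of a character sum weighted by a truncated divisor sum of Selberg's type. The use of such divisor sums to bound a second moment of primes from below is due to Goldston, see \cite{FG1}. The main point here is a bound for the fourth moment of $P$ which loses no logarithm. For this we truncate the sieve weights smoothly on the logarithmic scale, an idea that goes back to Barban and Vehov \cite{BV}, and expand the cutoff in a Fourier integral as in \cite[Appendix D]{GT}.

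\subsection{Sums longer than the modulus}
Let $\theta(x;q,a)$ be the sum of $\log p$ over $p\le x$ with $p\equiv a\pmod q$. By orthogonality,
$$\sum_{a=1}^{q-1}\Big(\theta(x;q,a)-\frac{\theta(x,\chi_0)}{q-1}\Big)^2=\|\theta(x,\chi)\|_2^2\ge\|\theta(x,\chi)\|_{4/3}^2 .$$
The left side cannot decrease if the mean is replaced by another number. So Proposition \ref{key} has the following consequence.

\begin{corollary}[Variance for a single modulus]\label{variance}
Let $\veps>0$ and let $x$ be sufficiently large. For every prime $q$ with $x^{2/3+\veps}\le q\le x$ we have
$$\sum_{a=1}^{q-1}\Big(\theta(x;q,a)-\frac{x}{q-1}\Big)^2\gg_\veps x\log x .$$
\end{corollary}

This is the conjectured order of magnitude. Friedlander and Goldston \cite{FG1,FG2} proved such a bound, for general moduli and with an explicit constant, in the same range under GRH. Their unconditional result requires $q=x^{1-o(1)}$. Harper and Soundararajan \cite{HS} proved an unconditional bound on average over $q\le Q$ for $Q\ge x^{1/2+\veps}$, and we refer to their paper for the earlier work of Liu, Perelli and Hooley.

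\begin{remark*}
For $x>q\log q$ we do not obtain the first moment. It would follow from Proposition \ref{key} and the upper bound $\|\theta(x,\chi)\|_2^2\ll x\log x$, which we cannot prove in that range. The Siegel--Walfisz theorem makes the threshold for $q$ ineffective in Proposition \ref{key} and its consequences. Theorem \ref{dense} does not depend on it.
\end{remark*}

\section{Proof of Theorems \ref{main} and \ref{dense}}
We write $e(t)=e^{2\pi it}$ and $L=\log q$. The Gauss sum of a character $\xi$ is $\tau(\xi)$, and $\tau_2(r)$ is the number of divisors of $r$.

\subsection*{Auxiliary lemmas}
Let $\psi(y,\xi)=\sum_{n\le y}\Lambda(n)\xi(n)$. A star restricts a sum to primitive characters.

\begin{lemma}[Vaughan, see {\cite[Chapter 28]{Dav}}]\label{vaughan}
For $x\ge2$ and $T\ge1$ we have
$$\sum_{r\le T}\frac r{\varphi(r)}\sideset{}{^*}\sum_{\xi\ (r)}\max_{y\le x}|\psi(y,\xi)|\ll\big(x+x^{5/6}T+x^{1/2}T^2\big)(\log xT)^4 .$$
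\end{lemma}

We need it with the weight $|\tau(\xi)|$. Estimates of this kind underlie the mean value theorems of Wolke \cite{Wol} and of Zhan and Liu \cite{ZL} for exponential sums over primes.

\begin{corollary}\label{weighted}
Let $\kappa>0$ and $R\le x^{1/3-\kappa}$. Then
$$\sum_{r\le R}\frac1{\varphi(r)}\sum_{\substack{\xi\ (r)\\ \xi\ne\xi_0}}|\tau(\bar\xi)|\max_{y\le x}|\theta(y,\xi)|\ll_\kappa x .$$
\end{corollary}

\begin{proof}
If $\xi$ is induced by the primitive character $\xi^*$ modulo $f$, then $|\tau(\bar\xi)|\le\sqrt f$ and $\theta(y,\xi)=\psi(y,\xi^*)+O(x^{1/2})$. Also $\sum_{r\le R,\,f|r}1/\varphi(r)\ll(\log x)/\varphi(f)$. Hence the sum is
$$\ll x^{1/2}R^{3/2}+(\log x)\sum_{1<f\le R}\frac{\sqrt f}{\varphi(f)}\sideset{}{^*}\sum_{\xi\ (f)}\max_{y\le x}|\psi(y,\xi)| .$$
The terms with $f\le(\log x)^{10}$ contribute $O(x)$ by the Siegel--Walfisz theorem. By Lemma \ref{vaughan}, applied on dyadic ranges, the others contribute
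$$\ll(\log x)^5\big(x(\log x)^{-5}+x^{5/6}R^{1/2}+x^{1/2}R^{3/2}\big)\ll x .\qedhere$$
\end{proof}

\begin{lemma}\label{mertens}
For real $t$ and $T\ge0$ we have
\begin{align}
\sum_{p<q}\frac{\cos(t\log p)}p&=-\log\Big(\frac1L+|t|\Big)+O\big(\log(2+|t|)\big),\label{m1}\\
\sum_{p<q}\frac1p\min\Big(1,\frac{T\log p}L\Big)&\le\log(1+T)+O(1).\label{m2}
\end{align}
\end{lemma}

\begin{proof}
By Mertens' estimates the first sum is $\log|\zeta(1+1/L+it)|+O(1)$. For $|t|\le1$ we use the pole of $\zeta$. For $|t|>1$ we use that $\zeta$ and $1/\zeta$ are bounded by a power of $\log(2+|t|)$ in $\Re s\ge1$. For \eqref{m2} split the sum at $\log p=L/(1+T)$.
\end{proof}

The last lemma is a special case of \cite[Corollary 1]{BC}, which sharpens a theorem of Duke, Friedlander and Iwaniec \cite{DFI}. It is needed only when $x$ is close to $q^{1/2}$, and any power saving would serve.

\begin{lemma}[Bettin--Chandee]\label{det}
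Let $f_1,f_2$ be smooth functions with $f_i$ supported in $[M_i/2,M_i]$ and $f_i^{(j)}\ll_jM_i^{-j}$. Let $\alpha$ and $\beta$ be sequences supported in $[N_1/2,N_1]$ and $[N_2/2,N_2]$. Suppose that $M_1N_2=M_2N_1$. For every integer $\Delta\ne0$ and every $\kappa>0$,
\begin{multline*}
\sum_{m_1n_2-m_2n_1=\Delta}f_1(m_1)f_2(m_2)\alpha_{n_1}\beta_{n_2}
=\sum_{(n_1,n_2)|\Delta}\frac{(n_1,n_2)}{n_1n_2}\alpha_{n_1}\beta_{n_2}\int f_1\Big(\frac{w+\Delta}{n_2}\Big)f_2\Big(\frac w{n_1}\Big)dw\\
+O\Big(\|\alpha\|_{\ell^2}\|\beta\|_{\ell^2}(N_1N_2)^{7/20}(N_1+N_2)^{1/4+\kappa}(M_1M_2)^\kappa\Big).
\end{multline*}
\end{lemma}

\subsection*{Proof of Proposition \ref{key}}
First let $x\le q^{1/2}$. Consider any sum $F(\chi)=\sum_{p\le x}a_p\chi(p)$ and put $A=\sum|a_p|^2$. Since $|F(\chi_0)|^2\le\pi(x)A$, orthogonality gives $\|F\|_2^2\ge A/2$ and $\|F\|_4^4\le2A^2$. From $\|F\|_2^2\le\|F\|_{4/3}\|F\|_4$ we get
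\begin{equation}\label{short}
\|F\|_{4/3}\gg A^{1/2}\qquad(x\le q^{1/2}).
\end{equation}
This proves the proposition in that range.

From now on $q^{1/2}<x\le q^{3/2-\veps}$, and implied constants may depend on $\veps$. Put
$$\delta=\min\Big(\frac\veps{10},\frac1{1000}\Big),\qquad Y=\frac qx,\qquad R_0=\max\Big(1,\frac1Y\Big),\qquad R=R_0q^{2\delta}.$$
Considering $x\le q$ and $x>q$ separately, we see that
\begin{equation}\label{sizes}
R^3\le xq^{-\delta},\qquad R<q,\qquad RY<q,\qquad R_0Y\ge1 .
\end{equation}

Fix smooth functions $v,V_0\ge0$, not identically zero, supported in $[\delta,2\delta]$ and $[\frac1{20},\frac1{10}]$ respectively. Let
$$\eta(r)=v\Big(\frac{\log(r/R_0)}L\Big),\qquad V=V_0',\qquad\widehat V(z)=\int V(y)e(yz)\,dy .$$
Thus $\eta$ is supported in $[R_0q^\delta,R]$. Since $\widehat V(z)=-2\pi iz\int V_0(y)e(yz)\,dy$, we have
\begin{equation}\label{Vhat}
\widehat V(0)=0,\qquad\Re\big(i\widehat V(z)\big)\gg z\quad(0\le z\le1).
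\end{equation}
Our polynomial is
\begin{equation}\label{P1}
P(\chi)=\sum_r\frac{\mu(r)\eta(r)}r\,\bar\chi(r)\sum_{(k,r)=1}V\Big(\frac k{rY}\Big)\chi(k).
\end{equation}
By \eqref{sizes}, all $r$ and $k$ that occur are less than $q$. Removing the condition $(k,r)=1$ by M\"obius inversion gives a second form,
\begin{equation}\label{P2}
P(\chi)=\sum_{d\le R}\frac{\lambda_d}d\,\bar\chi(d)\sum_kV\Big(\frac k{dY}\Big)\chi(k),\qquad
\lambda_d=\mu(d)\sum_{(m,d)=1}\frac{\mu^2(m)\eta(dm)}m .
\end{equation}
Here $\lambda_d\ll L$ and $\lambda_1\asymp L$. M\"obius inversion also shows that
\begin{equation}\label{ksum}
\sum_{(k,r)=1}V\Big(\frac k{rY}\Big)e\Big(\frac{kz}{rY}\Big)=\varphi(r)Y\widehat V(z)+O(\tau_2(r))\qquad(0\le z\le1).
\end{equation}
Taking $z=0$ we find $P(\chi_0)\ll L^2$.

We shall prove that
\begin{equation}\label{fourth}
\frac1{q-1}\sum_{\chi\ (q)}|P(\chi)|^4\ll Y^2L^2 .
\end{equation}
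By \eqref{P2} and orthogonality, the left side equals
\begin{equation}\label{expanded}
\sum_{d_1,\dots,d_4}\ \prod_{j=1}^4\frac{\lambda_{d_j}}{d_j}\ \sum_{h\in\mathbb Z}\ \sum_{d_3d_4k_1k_2-d_1d_2k_3k_4=hq}\ \prod_{j=1}^4V\Big(\frac{k_j}{d_jY}\Big)=S_0+S_1,
\end{equation}
where $S_0$ is the part with $h=0$.

\subsubsection*{Diagonal terms}
Let $X$ be a random completely multiplicative function whose values at primes are independent and uniform on the unit circle. Both \eqref{P1} and \eqref{P2} hold with $X$ in place of $\chi$, and $S_0=\E|P(X)|^4$.

There are Schwartz functions $\widetilde V,\tilde v$ with
$$V(y)=y^{-1/2}\int\widetilde V(t)y^{it}\,dt\quad(y>0),\qquad\eta(r)=\int\tilde v(u)(r/R_0)^{iu/L}\,du .$$
We insert these in \eqref{P1}, letting $r$ and $k$ run over integers with all prime factors less than $q$. This gives
$$P(X)=Y^{1/2}\iint\widetilde V(t)\tilde v(u)Y^{-it}R_0^{-iu/L}\prod_{p<q}Z_p(t,u)\,dt\,du,$$
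where
$$Z_p(t,u)=1+z-p^{iu/L}\bar z+\frac{z^2}{1-z},\qquad z=X(p)p^{-1/2+it}.$$

Take four pairs $(t_j,u_j)$, with corresponding $z_j$ and $Z_{p,j}$. Put
$$T=\sum_j(|t_j|+|u_j|),\qquad c_{jl}=\cos\big((t_j-t_l)\log p\big).$$
Each $Z_{p,j}-1$ has mean zero and equals $z_j-p^{iu_j/L}\bar z_j+O(1/p)$. The number $z_j-\bar z_j$ is purely imaginary, and $\E(z_j-\bar z_j)(z_l-\bar z_l)=-2c_{jl}/p$. Therefore
\begin{multline*}
\E\,Z_{p,1}Z_{p,2}\overline{Z_{p,3}Z_{p,4}}=1+\frac2p\big(c_{13}+c_{14}+c_{23}+c_{24}-c_{12}-c_{34}\big)\\
+O\Big(\frac1p\min\Big(1,\frac{T\log p}L\Big)+\frac1{p^{3/2}}\Big).
\end{multline*}
Let $D_{jl}=1/L+|t_j-t_l|$. Independence and Lemma \ref{mertens} give
$$\Big|\E\prod_{p<q}Z_{p,1}Z_{p,2}\overline{Z_{p,3}Z_{p,4}}\Big|\ll(2+T)^{O(1)}\Big(\frac{D_{12}D_{34}}{D_{13}D_{14}D_{23}D_{24}}\Big)^2 .$$
Suppose that $D_{13}$ is the smallest of the four factors in the denominator. Then $D_{12}\le D_{13}+D_{23}\le2D_{23}$, and likewise $D_{34}\le2D_{14}$. The other three cases are symmetric, so always
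$$\Big(\frac{D_{12}D_{34}}{D_{13}D_{14}D_{23}D_{24}}\Big)^2\le\frac{16}{D_{13}^2D_{24}^2}+\frac{16}{D_{14}^2D_{23}^2}.$$
The factor $(2+T)^{O(1)}$ is absorbed by the decay of $\widetilde V$ and $\tilde v$. Since $\int(1/L+|t|)^{-2}dt=2L$, we conclude that
\begin{equation}\label{S0}
S_0\ll Y^2L^2 .
\end{equation}

\subsubsection*{Off-diagonal terms}
In \eqref{expanded} we have $|h|q<R^4Y^2$. If $Y\le1$, then $R^4Y^2=q^{8\delta}Y^{-2}\le q$. If $1<Y\le q^{1/2-4\delta}$, then $R^4Y^2=q^{8\delta}Y^2\le q$. In both cases $S_1=0$. It remains to treat
$$q^{1/2-4\delta}<Y<q^{1/2},\qquad R_0=1,\qquad R=q^{2\delta},\qquad0<|h|\le R^4 .$$

Fix the $d_j$ and $h$, and put $a=d_3d_4$, $b=d_1d_2$. We apply Lemma \ref{det} with
$$m_1=k_2,\quad n_2=ak_1,\quad m_2=k_4,\quad n_1=bk_3,\quad\Delta=hq .$$
Here $M_1N_2=M_2N_1=abY^2/100$, $N_1,N_2\le R^3Y$ and $\|\alpha\|_{\ell^2}\|\beta\|_{\ell^2}\ll RY$. After summation over $h$ and the $d_j$ the error terms contribute $\ll q^\delta R^8Y^{39/20}$. This is $O(Y^2)$, because $q^{17\delta}\le Y^{1/20}$.

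In the main term let $g=(ak_1,bk_3)$. As $g<q$, the condition $g\mid hq$ means that $h=gl$ with $l\ne0$. Define
$$\Phi(y_1,y_3,z)=\frac{V(y_1)V(y_3)}{y_1y_3}\int V\Big(\frac{w+z}{y_1}\Big)V\Big(\frac w{y_3}\Big)dw,\qquad\Psi(z)=\iint\Phi(y_1,y_3,z)\,dy_1dy_3 .$$
These functions are smooth and compactly supported, and they vanish for $|z|\ge1$. By \eqref{Vhat}, $\int\Psi(z)\,dz=0$. Rescaling $w$ by $abY^2$ we obtain
$$S_1=\sum_{d_1,\dots,d_4}\prod_j\frac{\lambda_{d_j}}{d_j}\sum_{g\ge1}\sum_{l\ne0}\frac g{d_1d_3}\sum_{(ak_1,bk_3)=g}\Phi\Big(\frac{k_1}{d_1Y},\frac{k_3}{d_3Y},\frac{glq}{abY^2}\Big)+O(Y^2),$$
where only $g|l|\le R^4$ can occur.

Detect the condition $(ak_1,bk_3)=g$ by summing $\mu(m)$ over $gm\mid(ak_1,bk_3)$. Only $m\le R^3Y$ occur. For a given $m$, the variables $k_1$ and $k_3$ run over the multiples of
$$m'=\frac{gm}{(gm,a)}\qquad\text{and}\qquad m''=\frac{gm}{(gm,b)},$$
and $m',m''\ge m/R^2$. Comparing the sum over $k_1,k_3$ with the integral costs $O(1+R^3Y/m)$. Extending the resulting main terms to all $m$ costs $O(R^3Y)$. So the innermost sum is
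$$d_1d_3Y^2\rho(g)\Psi\Big(\frac{glq}{abY^2}\Big)+O(R^3YL),\qquad\rho(g)=\sum_{m\ge1}\frac{\mu(m)}{m'm''}.$$
The new error terms contribute $O(R^7YL^{10})=O(Y^2)$ to $S_1$.

The number $\rho(g)$ depends on $a$ and $b$. It is the probability that $(ak_1,bk_3)=g$ when the $p$-adic valuations of $k_1$ and $k_3$ are independent, each being at least $n$ with probability $p^{-n}$. In particular $\rho(g)\le ab/g^2$. Writing $\nu_p$ for the $p$-adic valuation, we have for $\Re s>0$
\begin{equation}\label{rho}
\sum_g\rho(g)g^{1-s}=\prod_p\Big(1+\sum_{n\ge1}\frac{w^n-w^{n-1}}{p^{(n-\nu_p(a))_++(n-\nu_p(b))_+}}\Big),\qquad w=p^{1-s}.
\end{equation}

Let $\widetilde\Psi(s)=\int_0^\infty(\Psi(z)+\Psi(-z))z^{s-1}dz$. This function is holomorphic for $\Re s>0$, vanishes at $s=1$, and is $O(|s|^{-1}(1+|s|)^{-3})$ for $0<\Re s\le2$. Hence for $z>0$
$$\sum_{l\ne0}\Psi(lz)=\frac1{2\pi i}\int_{(1/L)}\widetilde\Psi(s)\zeta(s)z^{-s}\,ds .$$
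Since $Y^2<q$ and $\int_{(1/L)}|\widetilde\Psi(s)\zeta(s)|\,|ds|\ll\log L$, it follows that
\begin{equation}\label{S1E}
S_1\ll Y^2+Y^2(\log L)\sup_{\Re s=1/L}|\mathcal E(s)|,\qquad
\mathcal E(s)=\sum_{d_1,\dots,d_4}\prod_j\frac{\lambda_{d_j}}{d_j^{1-s}}\sum_g\rho(g)g^{1-s}.
\end{equation}

For every $d$ composed of primes less than $q$ we have
$$\lambda_d=\int\tilde v(u)\mu(d)d^{iu/L}\prod_{p<q,\ p\nmid d}\big(1+p^{-1+iu/L}\big)\,du .$$
Together with \eqref{rho}, this writes $\mathcal E(s)$ as the integral of an Euler product $\prod_p\mathcal E_p$ against $\prod_j\tilde v(u_j)\,du_j$. For $p\ge q$ we have $\mathcal E_p=1+O(p^{-1-1/L})$, and the product of these factors is $O(1)$. For $p<q$ put $\omega_j=p^{iu_j/L}$. Then $|w|\asymp p$, $|w|\le p$, and
$$\mathcal E_p=A_0B_0+\sum_{n\ge1}(w^n-w^{n-1})A_nB_n,$$
where
$$A_n=\sum_{e_1,e_2\in\{0,1\}}p^{-(n-e_1-e_2)_+}\prod_{j=1}^2\Big(1+\frac{\omega_j}p\Big)^{1-e_j}\Big(-\frac{\omega_j}w\Big)^{e_j}$$
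and $B_n$ is formed in the same way from $\omega_3,\omega_4$. Let $U=\omega_1+\omega_2$ and $U'=\omega_3+\omega_4$. We have $A_n\ll p^{-n}$ and
$$A_0=1+\frac Up-\frac Uw+O(p^{-2}),\qquad A_1=\frac1p-\frac Uw+O(p^{-2}),$$
and the same holds for $B_n$ with $U'$. The terms $(U+U')/p$ cancel, and we are left with
$$\mathcal E_p=1+\frac w{p^2}+\frac{UU'-U-U'}w+O(p^{-2}).$$
The last numerator vanishes when all $\omega_j=1$, so it is $O(\min(1,\sum_j|u_j|\log p/L))$. By \eqref{m2} and Mertens' theorem, $\prod_p\mathcal E_p\ll L(2+\sum_j|u_j|)^{O(1)}$. Thus $\mathcal E(s)\ll L$, and \eqref{S1E} gives
$$S_1\ll Y^2L\log L .$$
With \eqref{S0}, this proves \eqref{fourth}.

\subsubsection*{Correlation with the primes}
For $F(\chi)=\sum_{p\le x}a_p\chi(p)$ let
$$C(F)=\frac1{q-1}\sum_{\chi\ (q)}\tau(\bar\chi)P(\chi)F(\chi).$$
We have $|\tau(\chi_0)|=1$, and $|\tau(\bar\chi)|=\sqrt q$ otherwise. H\"older's inequality and \eqref{fourth} give
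\begin{equation}\label{holder}
|C(F)|\ll(qYL)^{1/2}\|F\|_{4/3}+\frac{L^2}q|F(\chi_0)| .
\end{equation}
For any modulus $r$ and $(n,r)=1$,
\begin{equation}\label{gauss}
\frac1{\varphi(r)}\sum_{\xi\ (r)}\tau(\bar\xi)\xi(n)=e\Big(\frac nr\Big).
\end{equation}
Now take $F=\theta(x,\cdot)$. Using \eqref{gauss} modulo $q$, and writing $\bar r$ for the inverse of $r$, we get
$$C(F)=\sum_r\frac{\mu(r)\eta(r)}r\sum_{(k,r)=1}V\Big(\frac k{rY}\Big)\sum_{p\le x,\ p\ne q}(\log p)\,e\Big(\frac{pk\bar r}q\Big).$$
We pass to the modulus $r$ through the relation $\bar r/q\equiv-\bar q/r+1/(qr)\pmod1$. By \eqref{gauss} modulo $r$, the sum over $p$ is
$$\frac1{\varphi(r)}\sum_{\xi\ (r)}\tau(\bar\xi)\xi(-k\bar q)\sum_{p\le x}\xi(p)(\log p)\,e\Big(\frac px\cdot\frac k{rY}\Big)+O(L).$$
The principal character has Gauss sum $\mu(r)$. For the others we sum by parts, noting that $k\le rY$. The expression becomes
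$$\frac{\mu(r)}{\varphi(r)}\sum_{p\le x}(\log p)\,e\Big(\frac px\cdot\frac k{rY}\Big)+O\Big(L+\frac1{\varphi(r)}\sum_{\xi\ne\xi_0}|\tau(\bar\xi)|\max_{y\le x}|\theta(y,\xi)|\Big).$$
For each $r$ there are at most $rY$ values of $k$. By \eqref{sizes} and Corollary \ref{weighted}, the error terms contribute $O(xY)$ to $C(F)$. In the main term we sum over $k$ by \eqref{ksum}. The error from this is
$$\ll x\sum_r\frac{\eta(r)\tau_2(r)}{r\varphi(r)}\ll\frac x{R_0}\le xY .$$
Hence
$$C(F)=\lambda_1Y\sum_{p\le x}(\log p)\widehat V\Big(\frac px\Big)+O(xY).$$
By \eqref{Vhat} and Chebyshev's estimates, $|C(F)|\gg xYL=qL$ for large $q$. The last term of \eqref{holder} is $O(xL^2/q)=O(q)$. Therefore
$$\|\theta(x,\chi)\|_{4/3}\gg\frac{qL}{(qYL)^{1/2}}=(xL)^{1/2}.$$
Since $L\asymp\log x$, Proposition \ref{key} is proved.\qed

\subsection*{Proof of Theorem \ref{main}}
For $h\ge1$, the upper bound sieve shows that $p$ and $p+hq$ are both prime for $\ll(h/\varphi(h))\,x/(\log x)^2$ values of $p\le x$, see \cite[Corollary 3.14]{MV}. So for $x\le q\log q$
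$$\|\theta(x,\chi)\|_2^2\le\sum_{\substack{p,p'\le x\\ p\equiv p'\ (q)}}\log p\log p'\ll x\log x+x\sum_{1\le h\le x/q}\frac h{\varphi(h)}\ll x\log x .$$
This gives the upper bound for every $s\le2$.

Put $F=\theta(x,\cdot)$ and $\sigma=\sqrt{x\log x}$. Proposition \ref{key} with $\veps=1/4$ gives $\|F\|_{4/3}\ge2c_1\sigma$ with an absolute constant $c_1>0$. Let $E$ be the set of non-principal characters with $|F(\chi)|\ge c_1\sigma$. By the inequalities of Minkowski and H\"older,
$$c_1\sigma\le\|F1_E\|_{4/3}\le\Big(\frac{|E|}{q-1}\Big)^{1/4}\|F\|_2\ll\Big(\frac{|E|}q\Big)^{1/4}\sigma .$$
Hence $|E|\gg q$, and the lower bound for every $s>0$ follows.\qed

\subsection*{Proof of Theorem \ref{dense}}
Let $F(\chi)=\sum_{p\in\mathcal A}\chi(p)$. Orthogonality gives $\|F\|_2^2\le|\mathcal A|$. By the argument just given, it is enough to show that $\|F\|_{4/3}\gg|\mathcal A|^{1/2}$. For $x\le q^{1/2}$ this is \eqref{short}.

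For $q^{1/2}<x\le q^{1-\veps}$ we use the polynomial $P$ with $\delta=1/1000$, so that $R=q^{2\delta}\le x^{1/250}$. By \eqref{P2}, \eqref{gauss} and Poisson summation in $k$,
$$C(F)=\sum_{p\in\mathcal A}\sum_{d\le R}\frac{\lambda_d}d\sum_kV\Big(\frac k{dY}\Big)e\Big(\frac{pk\bar d}q\Big)
=Y\sum_{p\in\mathcal A}\ \sum_{\substack{n\in\mathbb Z\\ n\equiv p\ (q)}}\widehat V\Big(\frac nx\Big)\sum_{d|n}\lambda_d .$$
The terms with $n\ne p$ have $|n|/x\ge q^\veps/2$, and contribute $O(1)$ by the rapid decay of $\widehat V$. If $n=p>R$, the sum over $d$ is $\lambda_1$. So
$$C(F)=\lambda_1Y\sum_{p\in\mathcal A}\widehat V\Big(\frac px\Big)+O(RYL).$$
By Chebyshev's estimates, at least half of the primes in $\mathcal A$ are $\gg_\alpha x$. Thus \eqref{Vhat} gives $|C(F)|\gg YL|\mathcal A|$. The last term of \eqref{holder} is negligible in comparison, and we obtain
$$\|F\|_{4/3}\gg|\mathcal A|\Big(\frac Lx\Big)^{1/2}\gg|\mathcal A|^{1/2}.$$
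This completes the proof.\qed

\end{document}
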